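\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[thm]{Notations}
\newtheorem*{defin*}{Definition}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}

\newcommand{\rem}{\smallskip\noindent\textit{Remark:} }
\newcommand{\hG}{\widehat G}
\newcommand{\hB}{\widehat B}
\newcommand{\hT}{\widehat T}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\m}{\mathfrak m}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\sO}{\mathscr O}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathsf F}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Frob}{\mathrm{Frob}}
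\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{Ihara's lemma for adjoint groups over function fields and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ihara's lemma says that the degeneracy maps from spherical to Iwahori level stay injective modulo $l$. We prove it for every split adjoint group over a global function field, at the maximal ideals with irreducible Galois representation, for $l$ larger than the Coxeter number (with one exception for each of $E_7$ and $E_8$). Nothing is assumed about the Satake parameter or about the cardinality of the residue field modulo $l$. The proof goes through a local Ihara's lemma, valid over any non-archimedean local field. As applications we extend Ribet's level lowering and level raising theorems to all these groups.
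\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Ihara's lemma \cite{Ih} is the source of Ribet's level raising congruences \cite{Ri1}. Clozel, Harris and Taylor \cite{CHT} conjectured a version of it for definite unitary groups: away from Eisenstein ideals, the irreducible submodules of the space of modulo $l$ automorphic forms should be non-degenerate. Boyer \cite{Bo1} proved a local counterpart for the Lubin--Tate tower.

The global results known to us in the literature concern forms of $GL_n$. They treat Shimura curves \cite{DT,MS}, and unitary groups under local restrictions \cite{Bo2,Ya}. For instance \cite{Ya} requires $l$ to be banal and the Frobenius to be regular semisimple. Over a function field, the case of $GL_n$ follows from the Fourier expansion of cusp forms. That argument does not extend to other groups, where a cusp form need not be determined by its Whittaker coefficients.

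We prove here the lemma, in Ihara's original form, for groups of every Dynkin type over function fields. Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over a finite field of characteristic $p$. Let $G$ be a split adjoint group, $\hG$ its dual group and $W$ its Weyl group. Throughout, $l\neq p$ is a prime such that
\begin{quote}
$l$ exceeds the Coxeter number of each simple factor of $G$, and $l\neq19$ (resp. $l \neq 31$) if there is a factor of type $E_7$ (resp. $E_8$).
\end{quote}
Let $\OO$ be the ring of integers of a large enough finite extension of $\mathbb Q_l$, let $\varpi$ be a uniformizer, and put $k=\overline{\mathbb F}_l$.

Fix a non-empty finite subscheme $N\subset X$ and a place $v\notin N$, with residue field of cardinality $q$. Let $K\supset I$ be the standard hyperspecial and Iwahori subgroups of $G(F_v)$. Let $K_N^v$ be the principal congruence subgroup of level $N$ away from $v$. For $P\in\{K,I\}$ put
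$$A(P)=C_c\bigl(G(F)\backslash G(\mathbb A)/K_N^vP,\OO\bigr).$$
It is a module over the product $\TT$ of the spherical Hecke algebras at the places $w\notin N\cup\{v\}$. We write $T_{V,w}\in\TT$ for the operator attached to a representation $V$ of $\hG$. For a maximal ideal $\m\ni\varpi$ of $\TT$, we put $\overline A(P)_\m=A(P)_\m\otimes_\OO k$.

\begin{defin*}
A representation $r:\hG\to GL(U)$ on a finite free $\OO$-module is \emph{good} if the centre acts by a character and the trace form on $\hg=\mathrm{Lie}\,\hG$ is perfect. The ideal $\m$ is \emph{irreducible} if, for some good $U$, there is a continuous irreducible representation $\bar\rho:\mathrm{Gal}(\overline F/F)\to GL(U\otimes k)$, unramified outside $N\cup\{v\}$, with $\tr\bar\rho(\Frob_w)=T_{U,w} \bmod \m$ for all $w\notin N\cup\{v\}$.
\end{defin*}

The standard representation of a classical $\hG$ is good, and so is the adjoint representation of any $\hG$. So $\m$ is irreducible as soon as its residual Langlands parameter is irreducible in one of these representations.

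Let $R=k[\hT]$ be the Bernstein subalgebra of the Iwahori--Hecke algebra at $v$. It is free of rank $|W|$ over the spherical Hecke algebra $R^W$.

\begin{thm*}[cf. theorems \ref{ihara}, \ref{lower} and \ref{raise}]
Let $\m$ be irreducible.
\begin{enumerate}
\item The degeneracy map
$$R\otimes_{R^W}\overline A(K)_\m\longrightarrow \overline A(I)_\m,\qquad \theta\otimes f\mapsto \theta f,$$
is injective.
\item If $A(I)_\m\neq0$ and $\bar\rho$ is unramified at $v$, then $\m$ comes from a cuspidal representation of level $K_N^vK$.
\item Suppose that $\m$ comes from a cuspidal representation of level $K_N^vK$, whose Satake parameter at $v$ reduces to $s\in\hT(k)$. If $\alpha(s)=q$ for some root $\alpha$, then $\m$ also comes from a cuspidal representation of level $K^v_NI$ which is ramified at $v$.
\end{enumerate}
\end{thm*}

\rem the cases $q\equiv1 \bmod l$ and $l\mid[K:I]$ are included, and the Frobenius at $v$ may be scalar. Point (1) implies that every submodule of the Hecke module generated by the spherical forms is non-degenerate, cf. corollary \ref{nondeg}. Some such restriction on the submodules is needed for general $G$, because tempered $L$-packets have non-generic members. Point (2) is the analogue of Ribet's level lowering theorem \cite{Ri2}.

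\medskip

Let us describe the strategy. By Zhu's theorem \cite{Zhu}, the representations of $G(F_v)$ compactly induced from $K$ and $I$ become coherent complexes on the stack of parameters $(\Phi,u)$ with $u$ unipotent. We consider the Koszul complex of the equation $u=1$. Its \emph{cohomology sheaves} are twists of the spherical object by the $\bigwedge^i\hg$. The \emph{terms} of its tensor product with the Iwahori object are twists of the Iwahori object by the same representations. Comparing the two resulting filtrations gives the local Ihara's lemma \ref{local}: the only obstruction to injectivity is the cohomology of these twists on one side of the middle degree. Globally the twists are computed by stacks of shtukas, and for irreducible $\m$ excursion operators force their cohomology into the middle degree. The Taylor--Wiles method is not used.

Several ideas come from earlier work. Yang \cite{Ya} was the first to apply Zhu's theorem to Ihara's lemma, through an explicit computation at regular semisimple parameters which the Koszul complex replaces here. The functor of \S\ref{sec-functor} is modelled on the Igusa sheaf of \cite[\S6]{Zhu}; see \cite{LH} for an analytic version over function fields. The operators of \S\ref{sec-exc} are those of \cite{LZ}. Koszul complexes of this kind occur in the theory of tempered sheaves in geometric Langlands, cf. \cite{FR}. In characteristic zero, the propagation of genericity from one unramified place to the others is proved in \cite{OA}.

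Theorem \ref{local} also holds over $p$-adic fields. However, Shimura varieties do not supply all the twists that it needs, and we do not prove the conjecture of \cite{CHT} over number fields.

\section{Review on the Iwahori--Hecke algebra}

Until \S\ref{sec-zhu} included, and in \S\ref{sec-kos}, $E$ is any non-archimedean local field whose residue field has cardinality $q$ prime to $l$. We fix $q^{1/2}\in k$. The group $\hG\supset\hB\supset\hT$ is simply connected.

\subsection{The polynomial module}

\begin{nota}
Let $\mathcal H=k[I\backslash G(E)/I]$, with its Bernstein subalgebra $R=\bigoplus_\lambda k\theta_\lambda=k[\hT]$. Let $\rho$ be the half sum of the positive roots of $\hG$, and put
$$\Delta=\prod_{\alpha>0}(1-\theta_{-\alpha}),\qquad c=\prod_{\alpha>0}(q-\theta_{-\alpha}),\qquad \chi(x)=\sum_{w\in W}w(x/\Delta).$$
The Weyl character formula shows that $\chi$ maps $R$ to $R^W$.
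\end{nota}

We recall the following facts, cf. \cite{HKP}; they are identities over $\mathbb Z[q^{\pm1/2}]$. The centre $R^W$ of $\mathcal H$ is identified with the spherical Hecke algebra. The modules
$$k[I\backslash G(E)/K]=R\cdot1_K\quad\text{and}\quad k[K\backslash G(E)/I]=1_K\cdot R$$
are free of rank one over $R$. On the first one, the generator $T_s$ attached to a simple root $\alpha$ acts by
\begin{equation}\label{DL}
(T_s+1)x=(1+s)\Bigl(\frac{q-\theta_{-\alpha}}{1-\theta_{-\alpha}}\,x\Bigr).
\end{equation}
If $\Pi$ is a smooth representation and $\av:\Pi^I\to\Pi^K$ is the sum over $K/I$, then Macdonald's formula reads
\begin{equation}\label{mac}
\av(\theta f)=\chi(c\,\theta)f\qquad(\theta\in R,\ f\in\Pi^K).
\end{equation}

\subsection{A perfect pairing}

\begin{lemma}\label{pairing}
The $R^W$-module $R$ is free of rank $|W|$, and the pairing $(x,y)\mapsto\chi(xy)$ is perfect. Moreover $\chi(\theta_{-\rho}\,T_sx)=-\chi(\theta_{-\rho}\,x)$ for every simple reflection $s$.
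\end{lemma}

\begin{proof}
We have $\chi(\theta_{-\rho}x)=(\theta_\rho\Delta)^{-1}\sum_w\mathrm{sgn}(w)\,w(x)$. By \cite{St} there is a basis $(e_i)$ of $R$ such that $\det(we_i)$ is a unit times $(\theta_\rho\Delta)^{|W|/2}$. The determinant of $\bigl(\chi(\theta_{-\rho}e_ie_j)\bigr)$ is $\pm\det(we_i)^2(\theta_\rho\Delta)^{-|W|}$, hence a unit. Finally $\chi(\theta_{-\rho}\,\cdot)$ kills the $s$-invariant elements, and $(T_s+1)x$ is $s$-invariant by (\ref{DL}).
\end{proof}

\section{Review on the geometric objects}

\subsection{Isocrystals and Langlands parameters}\label{sec-zhu}

We use the categories of sheaves on perfect prestacks of \cite{Zhu}, with coefficients in $k$. For $P\in\{K,I\}$, let $\mathcal P$ be the corresponding subgroup of the loop group $LG$. Consider
$$\mathcal P\backslash LG/\mathcal P\xleftarrow{\ \mathrm{pr}\ }\Sht^{\mathrm{loc}}_P=LG/\mathrm{Ad}_\sigma\mathcal P\xrightarrow{\ \mathrm{Nt}\ }\Isoc=LG/\mathrm{Ad}_\sigma LG .$$
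The map $\mathrm{Nt}$ is ind-proper. Put $\Ch_P=\mathrm{Nt}_*\,\mathrm{pr}^!$. The image $c_P$ of the unit object is the representation $\text{c-Ind}_P^{G(E)}k$, placed on the closed stratum $BG(E)$ of $\Isoc$. In particular
$$\End(c_K)=R^W,\qquad \Hom(c_I,c_K)=R\cdot 1_K .$$

Let $\DD$ be the thick subcategory generated by the $\Ch_I(\mathcal F)$, with $\mathcal F$ constructible. For a representation $V$ of $\hG$, let $\mathcal S_V$ be the Satake sheaf and $Z(V)$ the central sheaf of \cite{Ga}, obtained from it by nearby cycles. We fix an element $\tau$ of the inertia group which generates the tame quotient.

On the dual side, the equation $\Phi u\Phi^{-1}=u^q$ defines in $\hG\times\hG$ a complete intersection of dimension $\dim \hG$, cf. \cite[\S VIII.1]{FS}. Let $\LL$ be the quotient by $\hG$ of its open and closed part on which $u$ is pointwise unipotent. Let $\LL^{ur}=[\hG/\hG]$ be the closed substack $u=1$. Let $\LL_B$ be the derived stack defined by the same equation, with $\Phi$ in $\hB$, with $u$ and the equation in the unipotent radical of $\hB$, and modulo $\hB$. We denote by $\pi:\LL_B\to\LL$ the natural map.

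\begin{thm}[Zhu, {\cite[theorems 1.6 and 5.4, \S5.1]{Zhu}}]\label{zhu}
There is an exact fully faithful functor $\mathbb L:\DD\to D^b\mathrm{Coh}(\LL)$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\mathbb L\,\Ch_I(Z(V)\star\mathcal F)\simeq V\otimes\mathbb L\,\Ch_I(\mathcal F)$, naturally in $V$ and $\mathcal F$ and compatibly with tensor products. The monodromy of $\tau$ on $Z(V)$ corresponds to the action of $u$ on $V$.
\item[(b)] We have $\mathbb L(c_I)\simeq\pi_*\sO_{\LL_B}$ and $\mathbb L(c_K)\simeq\sO_{\LL^{ur}}$.
\end{enumerate}
\end{thm}

Point (a) expresses that $\mathbb L$ is induced by the equivalence of Bezrukavnikov and Riche \cite{BR}, which extends the construction of \cite{AB}. We identify $\DD$ with its image, which is stable under $V\otimes-$. The next lemma shows in particular that $c_K$ lies in $\DD$.

\begin{lemma}\label{LH}
Let $\mathsf H=H_*(G/B,k)$, a complex concentrated in degrees $\leq0$. Then
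$$(V\otimes c_K)\otimes\mathsf H\simeq\Ch_K(\mathcal S_V)\otimes \mathsf H .$$
\end{lemma}

\begin{proof}
Let $\mathcal K_V$ be the $!$-pullback of $\mathcal S_V$ to $\mathcal I\backslash LG/\mathcal I$. The direct image of $Z(V)$ on the affine Grassmannian is $\mathcal S_V$, cf. \cite{Ga}, so that $Z(V)\star\mathcal K_1\simeq\mathcal K_V$.

The map $\Sht^{\mathrm{loc}}_I\to\Sht^{\mathrm{loc}}_K$ is a base change of $BB\to BG$. As $l\nmid|W|$, the cohomology of $G/B$ is generated by Chern classes of equivariant line bundles. The Leray--Hirsch theorem then gives $\Ch_I(\mathcal K_V)\simeq\Ch_K(\mathcal S_V)\otimes\mathsf H$. It remains to apply theorem \ref{zhu}(a) with $\mathcal F=\mathcal K_1$.
\end{proof}

\subsection{Stacks of shtukas}\label{sec-sht}

We return to the global notations, with $E=F_v$. Let $\Gamma$ be the Weil group of $F$ and $\Gamma^0$ its geometric part. Representations over $\OO$ are always finite free.

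For a finite set $J$ and a representation $V$ of $\hG^J$ over $\OO$, let $H^j_{J,V}(P)$ be the compactly supported cohomology of the geometric generic fibre of the stack of shtukas of level $K_N^vP$, with coefficients in the Satake sheaf of $V$. The middle degree is $j=0$. We omit $J$ when it has one element, and we write $H^j_V(P;k)$ for the cohomology with coefficients in $k$.

We use the following results, due to Lafforgue \cite[\S\S6, 10]{Laf} and, over $\OO$, to Xue \cite[\S\S5, 7, 8]{X1}, \cite{X2}.

\begin{enumerate}
\item[(S1)] The $\TT$-modules $H^j_{J,V}(P)$ are functorial in $V$, and have fusion isomorphisms for the maps $J\to J'$. They carry a compatible action of $\Gamma^J$, continuous on $(\Gamma^0)^J$. All this commutes with the Hecke operators at $v$.
\item[(S2)] Each $H^j_{J,V}(P)$ is finitely generated over the Hecke algebra at any one place $w\notin N\cup\{v\}$.
\item[(S3)] The excursion operator attached to the character of $V$ and to $\Frob_w$ is $T_{V,w}$.
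\item[(S4)] We have $H^0_1(P)=A(P)$, and $H^j_1(P)=0$ for $j\neq0$.
\end{enumerate}
At Iwahori level, (S2) follows from the case of full level at $v$ by the Hochschild--Serre spectral sequence. Point (S4) uses $N\neq\emptyset$, which makes the automorphism groups of our bundles $p$-groups.

Fix a geometric point $x$ above $v$. Let $Y_P$ be the perfection of the fibre at $x$ of the stack of shtukas with one leg, level $N$, and parahoric level $P$ at $v$. For a constructible $\mathcal F$ on $\mathcal P\backslash LG/\mathcal P$, let $\mathcal F_Y$ be its $!$-pullback to $Y_P$.

The stack of shtukas and the Beilinson--Drinfeld Grassmannian are smooth over the truncated local Hecke stack, with the same relative dimension. Hence the nearby cycles of the Satake sheaf of $V$ are $Z(V)_Y$ for $P=I$, and $(\mathcal S_V)_Y$ for $P=K$.

\begin{thm}[Xue \cite{X2} for $K$, Eteve--Xue \cite{EX} for $I$]\label{EX}
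The specialization maps
$$H^j_c\bigl(Y_K,(\mathcal S_V)_Y\bigr)\to H^j_V(K),\qquad H^j_c\bigl(Y_I,Z(V)_Y\bigr)\to H^j_V(I)$$
are isomorphisms. The same therefore holds with coefficients in $k$.
\end{thm}

\subsection{The functor attached to shtukas}\label{sec-functor}

A \emph{cohomological functor} on $\DD$ will mean a contravariant $k$-linear functor $\FF^0$ to vector spaces which turns triangles into long exact sequences. We put $\FF^j(M)=\FF^0(M[-j])$. The linear dual is denoted by $(-)^\vee$, and $\TT$ acts on it by transposition.

\begin{propo}\label{functor}
There is a cohomological functor $\FF$ on $\DD$, with values in $\TT$-modules, such that for all representations $V,U$ of $\hG$ over $\OO$:
\begin{enumerate}
\item[(i)] $\FF^j(V\otimes c_I)\simeq H^{-j}_V(I;k)^\vee$, naturally in $V$;
\item[(ii)] $\FF^j(V\otimes c_K)$ is a direct factor of a finite sum of modules $H^i_V(K;k)^\vee$ with $i\geq-j$;
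\item[(iii)] $\FF^0(c_P)=\Hom_\OO(A(P),k)$ is the space of all $k$-valued automorphic functions of level $K_N^vP$, and the morphisms between $c_I$ and $c_K$ act by the usual Hecke operators;
\item[(iv)] under (i), the automorphism $u\otimes1$ of $U\otimes U^*\otimes c_I$ induces the transpose of $(\tau,1)\in\Gamma^2$, acting through the fusion isomorphism for $U\boxtimes U^*$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\mathrm{Ig}$ be the following prestack. Its points over a perfect affine scheme $S$ are the $G$-torsors on $(X\setminus v)\times S$, with a level structure along $N$ and a compatible isomorphism with their Frobenius pullback, whose restriction to the punctured disc at $x$ is trivial \'etale locally on $S$. Restriction to this disc, with the $\deg(v)$-th iterate of the Frobenius, defines $\mathrm{loc}:\mathrm{Ig}\to\Isoc$.

An extension of the torsor across $x$ is carried by the Frobenius to the other points above $v$. So Beauville--Laszlo gluing gives
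$$Y_P=\mathrm{Ig}\times_{\Isoc}\Sht_P^{\mathrm{loc}} .$$
We put $\FF^j(M)=\mathrm{Ext}^j(\mathrm{loc}^!M,\omega_{\mathrm{Ig}})$. The Hecke correspondences away from $v$ are finite \'etale and lie over $\Isoc$, so $\TT$ acts on $\FF^j(M)$, naturally in $M$.

As $\mathrm{Nt}$ is ind-proper, base change and adjunction give
$$\FF^j(\Ch_P\mathcal F)=\mathrm{Ext}^j(\mathcal F_Y,\omega_{Y_P})=H^{-j}_c(Y_P,\mathcal F_Y)^\vee .$$
Point (i) now follows from theorems \ref{zhu}(a) and \ref{EX}. By lemma \ref{LH}, $\FF^j(V\otimes c_K)$ is a direct factor of a sum of modules $\FF^{j-a}(\Ch_K\mathcal S_V)$ with $a\geq0$, whence (ii).

For (iii), the unit object is supported on the discrete stack $G(F)\backslash G(\mathbb A)/K_N^vP$. The morphism $c_{P}\to c_{P'}$ attached to a double coset $PgP'$ is defined by the finite \'etale correspondence $BP\leftarrow B(P\cap gP'g^{-1})\to BP'$ over $\Isoc$. Its base change to $\mathrm{Ig}$ is the usual Hecke correspondence.

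For (iv) we argue as in \cite{Sa}. Let $\overline S$ be the normalization, in a separable closure of its function field, of the strict henselization of $X$ at $x$. Let $j:\bar\eta\to\overline S$ be its generic point. On the stack of iterated shtukas with two legs in $\overline S\times\overline S$, consider the twisted product of $j_*\mathcal S_U$ and $j_*\mathcal S_{U^*}$. Its compactly supported cohomology sheaves are equivariant for two copies of the inertia group.

Their stalk at $(x,x)$ is the cohomology of $(Z(U)\star Z(U^*))_Y$, and $(\tau,1)$ acts there by the monodromy of the first factor. On $\bar\eta\times\bar\eta$ they are constant by \cite{X2}, and the equivariant structure gives the action of (S1). The specialization map from $(x,x)$ to $\bar\eta\times\bar\eta$ is therefore equivariant. Restricting to the diagonal and using the K\"unneth formula for nearby cycles, we see that it is the isomorphism of theorem \ref{EX} for $U\otimes U^*$. We conclude by theorem \ref{zhu}(a).
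\end{proof}

\section{Two filtrations of a Koszul complex}\label{sec-kos}

\subsection{The Koszul complex of the monodromy}

Fix a good representation $(U,r)$, for instance the adjoint one. We view $\hg$ as a direct factor of $\End U$, and identify it with $\hg^*$ by the trace form.

\begin{nota}
Let $\lambda:\hG\to\hg^*$ be the map $\lambda(g)(\xi)=\tr\bigl((r(g)-1)\xi\bigr)$. Let $\Kos$ be the Koszul complex of the section $\lambda(u)$ on $\LL$:
$$\Kos=\Bigl[\cdots\to\textstyle\bigwedge^2\hg\otimes\sO_\LL\to\hg\otimes\sO_\LL\to\sO_\LL\Bigr],$$
with $\sO_\LL$ in degree $0$. Let $\partial:\hg\otimes c_I\to c_I$ be the morphism induced by its last differential.
\end{nota}

\begin{lemma}\label{cohkos}
The section $\lambda(u)$ cuts out $\LL^{ur}$ scheme-theoretically, and the cohomology sheaf of $\Kos$ in degree $-i$ is $\bigwedge^i\hg\otimes c_K$. In particular $\Kos\in\DD$.
\end{lemma}

\begin{proof}
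The map $\lambda$ is equivariant, vanishes at $1$, and is \'etale there because the trace form is perfect. Every unipotent class has $1$ in its closure, so $\lambda$ has no other unipotent zero. Near the unipotent variety, the Koszul complex of $\lambda$ on $\hG$ is thus a resolution of the reduced point $1$. This proves the first assertion.

Consider $e:\hG\times\hG\to\hG$, $e(\Phi,u)=\Phi u\Phi^{-1}u^{-q}$. The fibre $e^{-1}(1)$ has the expected dimension, so it coincides with the derived fibre. Therefore $\Kos$ is the structure sheaf of the derived locus $e=1$, $u=1$. Impose first $u=1$. We obtain $\hG\times\{1\}$, on which $e$ is the constant map $1$. The cohomology sheaf in degree $-i$ is then
$$\mathrm{Tor}_i^{\sO_{\hG}}(k,k)\otimes\sO_{\LL^{ur}}=\textstyle\bigwedge^i\hg^*\otimes\sO_{\LL^{ur}}. \qedhere$$
\end{proof}

\begin{lemma}\label{split}
There are morphisms $\sO_\LL^{\oplus|W|}\xrightarrow{\ \iota\ }c_I\xrightarrow{\ \varphi\ }c_K^{\oplus|W|}$ in $D^b\mathrm{Coh}(\LL)$ whose composite is the direct sum of the restriction maps $\sO_\LL\to\sO_{\LL^{ur}}$.
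\end{lemma}

\begin{proof}
Sending $\Phi\in\hB$ to its image in $\hT$ makes each element of $R$ a function on $\LL_B$. This gives a map $R\to\Hom(\sO_\LL,c_I)$. Restriction to $u=1$ gives a morphism $c_I\to\pi'_*\sO$, where $\pi':[\hB/\hB]\to[\hG/\hG]$ is the Grothendieck--Springer map.

The source and target of the proper map $\pi'$ are smooth, with trivial canonical bundles. Grothendieck duality therefore gives a trace $\mathrm{Tr}:\pi'_*\sO\to\sO_{\LL^{ur}}$. Over the regular semisimple locus, $\pi'$ is a $W$-covering whose Jacobian at $t\in\hT$ is $\pm\det(1-\mathrm{Ad}\,t^{-1}\mid\hg/\widehat{\mathfrak b})$. This equals $\Delta(t)$ up to a unit of $R$. Hence there is $\varepsilon\in R^\times$ with $\mathrm{Tr}(y)=\chi(\varepsilon y)$ for all $y\in R$.

By lemma \ref{pairing}, there are bases $(e_i)$ and $(e'_i)$ of $R$ with $\mathrm{Tr}(e'_ie_j)=\delta_{ij}$. We take $\iota=(e_j)_j$ and $\varphi=(\mathrm{Tr}(e'_i\,\cdot))_i$.
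\end{proof}

\begin{lemma}\label{gen}
The complex $\Kos\otimes c_I$ lies in the thick subcategory generated by the $V\otimes c_K$, where $V$ runs over the representations of $\hG_{ad}$.
\end{lemma}

\begin{proof}
Its cohomology sheaves are killed by $\lambda(u)$. They are thus coherent sheaves on $\LL^{ur}$, on which the centre of $\hG$ acts trivially. Let $\mathcal G$ be one of them. It is a perfect complex on the smooth stack $\LL^{ur}$.

The map $(\Phi,u)\mapsto\Phi$ is a retraction of $\LL$ onto $\LL^{ur}$, so $\mathcal G$ is the restriction of a perfect complex on $\LL$. As $\hG$ is simply connected, the perfect complexes on $\LL$ are generated under cones and retracts by the $V\otimes\sO_\LL$, cf. \cite[theorems VIII.5.1 and VIII.5.2]{FS}. We restrict to $\LL^{ur}$ and keep the direct factors with trivial central character.
\end{proof}

\subsection{The local Ihara's lemma}

For a cohomological functor $\FF$, the identification $\Hom(c_I,c_K)=R\cdot 1_K$ defines a degeneracy map
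$$D:R\otimes_{R^W}\FF^0(c_K)\longrightarrow\FF^0(c_I).$$

\begin{thm}\label{local}
Let $\FF$ be a cohomological functor on $\DD$ with $\dim\FF^0(c_K)<\infty$. Suppose that
$$\FF^j\bigl(\textstyle\bigwedge^i\hg\otimes c_P\bigr)=0\qquad\text{for all } j<0,\ i\geq0,\ P\in\{K,I\}.$$
\begin{enumerate}
\item The degeneracy map $D$ is injective.
\item If moreover $\FF^j(V\otimes c_K)=0$ for all $j$ and all representations $V$ of $\hG_{ad}$, then $\FF^0(\partial):\FF^0(c_I)\to\FF^0(\hg\otimes c_I)$ is injective.
\end{enumerate}
\end{thm}

\begin{proof}
By hypothesis, $\FF^j$ kills $\bigwedge^i\hg\otimes c_P[i]$ for $j<i$.

\smallskip\noindent\textit{First step}: we filter $\Kos$ by its cohomology sheaves. By lemma \ref{cohkos}, the fibre of the augmentation $\epsilon:\Kos\to c_K$ is an iterated extension of the $\bigwedge^i\hg\otimes c_K[i]$ with $i\geq1$. It is killed by $\FF^{-1}$ and $\FF^0$, so that
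\begin{equation}\label{step1}
\FF^0(\epsilon):\FF^0(c_K)\xrightarrow{\ \sim\ }\FF^0(\Kos).
\end{equation}

\smallskip\noindent\textit{Second step}: we filter $\Kos\otimes c_I$ by the terms of $\Kos$. The cone $C$ of $c_I\to\Kos\otimes c_I$ is an iterated extension of the $\bigwedge^i\hg\otimes c_I[i]$ with $i\geq1$. Thus $\FF^0(C)=0$, and $\FF^1(C)$ injects into $\FF^0(\hg\otimes c_I)$. We obtain an exact sequence
\begin{equation}\label{step2}
0\to\FF^0(\Kos\otimes c_I)\to\FF^0(c_I)\xrightarrow{\ \FF^0(\partial)\ }\FF^0(\hg\otimes c_I).
\end{equation}
Together with lemma \ref{gen}, this proves (2).

\smallskip\noindent\textit{Third step}: the section $\lambda(u)$ vanishes on $\LL^{ur}$, so $\Kos\otimes c_K$ has zero differential and projects onto its degree zero term $c_K$. Let $\psi$ be the composite
$$\Kos\otimes c_I\xrightarrow{\ 1\otimes\varphi\ }\Kos\otimes c_K^{\oplus|W|}\longrightarrow c_K^{\oplus|W|}.$$
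By lemma \ref{split} we have $\psi\circ(1\otimes\iota)=\epsilon^{\oplus|W|}$. This is an identity in $\DD$, since $\mathbb L$ is fully faithful. By (\ref{step1}), $\FF^0(\psi)$ is therefore injective. The composite of $\psi$ with $c_I\to\Kos\otimes c_I$ is $\varphi$. By (\ref{step2}), $\FF^0(\varphi)$ is then injective.

\smallskip\noindent\textit{Last step}: the components of $\varphi$ belong to $\Hom(c_I,c_K)=R\cdot1_K$. Writing them in a basis of $R$ over $R^W$, we find $\FF^0(\varphi)=D\circ\mu$, where $\mu$ is an endomorphism of the finite-dimensional space $\FF^0(c_K)^{\oplus|W|}$. As $\FF^0(\varphi)$ is injective, $\mu$ is bijective and $D$ is injective.
\end{proof}

\section{Non-degeneracy property for automorphic forms}

From now on $\m$ is irreducible, with associated $(U,r)$ and $\bar\rho$. We enlarge $\OO$ so that $\m$ has the same residue field as $\OO$. We use this $U$ to define $\Kos$.

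\subsection{Cohomology of shtukas at an irreducible ideal}\label{sec-exc}

Let $V,V'$ be representations of $\hG$ over $\OO$. Let $a:\hG^n\to\Hom(V,V')$ be a morphism which is equivariant for conjugation, and let $\gamma\in\Gamma^n$. We can write
$$a(g)=(1\otimes\xi)\circ(1\otimes(g,1))\circ y,$$
where $M$ is a representation of $\hG^{n+1}$, and $y:V\to V'\otimes M$ and $\xi:M\to\OO$ are equivariant for the diagonal $\hG$. Indeed, take for $M$ a large enough finite submodule of $\OO[\hG^n]=\OO[\hG\backslash\hG^{n+1}]$, and for $\xi$ the evaluation at $1$. Following \cite{LZ}, we define $S_{a,\gamma}$ as the composite
$$H^j_V(P)\xrightarrow{\ y\ }H^j_{\{*,1,\dots,n,0\},V'\boxtimes M}(P)\xrightarrow{(1,\gamma,1)}H^j_{\{*,1,\dots,n,0\},V'\boxtimes M}(P)\xrightarrow{\ \xi\ }H^j_{V'}(P).$$

Any triple $(M,y,\xi)$ maps to the one above by taking matrix coefficients. So by (S1) the operator depends only on $a$ and $\gamma$. Taking direct sums and tensor products of triples, we see that it is additive in $a$ and that $S_{ba,\gamma}=S_{b,\gamma}S_{a,\gamma}$.

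For an invariant function $a$ we recover the usual excursion operators, which satisfy the relations of \cite[\S10]{Laf}. We write $t(\gamma)=S_{\tr r,\gamma}$.

\begin{lemma}\label{trace}
For all $\gamma\in\Gamma$, the operator $t(\gamma)$ acts on $H^j_V(P)/\m$ by the scalar $\tr\bar\rho(\gamma)$.
\end{lemma}

\begin{proof}
The operator is computed from the action of $\Gamma$ on one leg of $H^j_{V\boxtimes U\boxtimes U^*}(P)/\m$. This module is finite by (S2), so the action factors through a finite Galois group. Both $t(\gamma)$ and $\tr\bar\rho(\gamma)$ depend only on the conjugacy class of $\gamma$. By Chebotarev's theorem we may thus suppose $\gamma=\Frob_w$, and then (S3) applies.
\end{proof}

Put $n=(\mathrm{rank}\,U)^2$. By Burnside's theorem we can fix $\gamma=(\gamma_1,\dots,\gamma_n)$ such that the $\bar\rho(\gamma_i)$ form a basis of $\End(U\otimes k)$. Consider the invariant function
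$$\delta(g_1,\dots,g_n)=\det\bigl(\tr r(g_ig_j)\bigr)_{i,j}.$$
By lemma \ref{trace}, $S_{\delta,\gamma}$ acts on $H^j_V(P)/\m$ by a non-zero scalar. By (S2) and Nakayama's lemma,
\begin{equation}\label{inv}
S_{\delta,\gamma}\ \text{ is an automorphism of }\ H^j_V(P)_\m .
\end{equation}

\begin{propo}\label{summand}
Let $V$ be a representation of $\hG_{ad}$ over $\OO$. There is an integer $b$ such that $H^j_V(P)_\m$ is a direct factor of $H^j_1(P)_\m^{\oplus b}$, compatibly with the Hecke operators at $v$. In particular it is zero for $j\neq0$ and torsion free for $j=0$, and $H^j_V(P;k)_\m=0$ for $j\neq0$.
\end{propo}

\begin{proof}
The group $\hG_{ad}$ acts on $\End U$, which has $\hg$ as a direct factor. So it is a closed subgroup of $GL(\End U)$, and it acts freely on the scheme $\mathcal B$ of bases of $\End U$. As $\hG_{ad}$ is reductive, the quotient $\mathcal B/\hG_{ad}$ is affine, cf. \cite[\S9]{Al}.

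The equivariant bundle $V\otimes\sO_{\mathcal B}$ therefore descends to a finite projective module. So it is an equivariant direct factor of some $\sO_{\mathcal B}^{\oplus b}$.

The map $g\mapsto(r(g_i))_i$ sends the open subscheme $\delta\neq0$ of $\hG^n$ equivariantly to $\mathcal B$. Pulling back and clearing denominators, we obtain equivariant morphisms
$$a:\hG^n\to\Hom(V,\OO^b),\qquad a':\hG^n\to\Hom(\OO^b,V),$$
with $a'a=\delta^e\,\mathrm{id}_V$ for some $e\geq0$. Then $S_{a',\gamma}S_{a,\gamma}=S_{\delta,\gamma}^e$, and we conclude by (\ref{inv}) and (S4).
\end{proof}

\subsection{Finiteness and duality}

\begin{propo}\label{finite}
The module $A(P)_\m$ is a direct factor of $A(P)$. It is finite free over $\OO$ and consists of cusp forms.
\end{propo}

\begin{proof}
Let $T$ be the image of $\TT$ in $\End A(I)$. It is of finite type over $\OO$ by (S2). We may suppose that $\m$ is a maximal ideal of $T$. Let $\mathfrak p\subset\m$ be a prime of $T$ containing $\varpi$, and let $\Omega$ be an algebraic closure of its residue field.

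The excursion operators have a common eigenvector in the non-zero finite-dimensional space $A(I)\otimes_T\Omega$. By \cite[theorem 4.5]{BHKT}, their eigenvalues are given by a homomorphism $\sigma:\Gamma\to\hG(\Omega)$. By (\ref{inv}) we have $\delta(\sigma(\gamma))\neq0$, so $r\sigma$ is irreducible.

By (S1) and (S2), an open subgroup $\Gamma'$ of $\Gamma^0$ acts trivially on the first leg of $H^0_{U\boxtimes U^*}(I)/\varpi$. Then $\tr r\sigma(gg')=\tr r\sigma(g)$ for $g\in\Gamma$ and $g'\in\Gamma'$, whence $r\sigma(\Gamma')=1$ by Burnside's theorem.

Thus $r\sigma(\Gamma^0)$ is finite, and some element of non-zero degree has central image. This image is a scalar of determinant $1$, so $r\sigma(\Gamma)$ is finite. As $\ker r$ is finite, $\sigma$ has finite image. By (S3) the ring $T/\mathfrak p$ is then algebraic over $\mathbb F_l$, so $\mathfrak p=\m$.

We have shown that $T$ is quasi-finite over $\OO$ at $\m$. As $\OO$ is henselian, $T=T_\m\times T'$ with $T_\m$ finite over $\OO$. This proves the first two assertions for $A(I)$, and so for $A(K)\subset A(I)$. Finally, compactly supported Hecke-finite functions are cuspidal, cf. \cite[proposition 8.23]{Laf}.
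\end{proof}

Let $\m^*$ be the image of $\m$ under the involution $T_{V,w}\mapsto T_{V^*,w}$. It is irreducible, with data $(U^*,\bar\rho)$. The operators $T_{V,w}$ and $T_{V^*,w}$ are adjoint for the pairing
$$\langle f,f'\rangle=\sum_z f(z)f'(z)/|\mathrm{Aut}(z)|,$$
in which the denominators are powers of $p$. By proposition \ref{finite}, this pairing is perfect between $A(P)_\m$ and $A(P)_{\m^*}$.

\subsection{Ihara's lemma}

\begin{thm}\label{ihara}
The map $D:R\otimes_{R^W}\overline A(K)_\m\to\overline A(I)_\m$ is injective.
\end{thm}

\begin{proof}
Let $\FF_\m$ be the localization at $\m$ of the functor of proposition \ref{functor}. It is again a cohomological functor.

Let $V$ be a representation of $\hG_{ad}$ over $\OO$, and let $i\neq0$. By proposition \ref{summand} and (S2), the module $H^i_V(P;k)$ is killed by an element of $\TT\setminus\m$, and hence so is its dual. By points (i) and (ii) of proposition \ref{functor}, we get $\FF^j_\m(V\otimes c_P)=0$ for $j<0$. This applies to the exterior powers of $\hg$.

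By point (iii) and proposition \ref{finite}, we have
$$\FF^0_\m(c_P)=\Hom_\OO(A(P)_\m,k)=\overline A(P)_{\m^*},$$
which is finite dimensional. Theorem \ref{local}(1) thus gives the result for $\m^*$. It remains to exchange $\m$ and $\m^*$.
\end{proof}

\rem by proposition \ref{summand}, the same injectivity holds for the middle cohomology $H^0_V(-)_\m\otimes k$, for every representation $V$ of $\hG_{ad}$ over $\OO$. These groups play the role of the cohomology of Shimura varieties.

\smallskip
Say that an $\mathcal H$-module is \emph{non-degenerate} if it has a non-zero linear form on which all the $T_s$ act by $-1$. In characteristic zero this is the usual criterion for the existence of a Whittaker model.

\begin{corol}\label{nondeg}
Every non-zero $\mathcal H$-submodule of $\mathcal H\cdot\overline A(K)_\m$ is non-degenerate.
\end{corol}

\begin{proof}
Put $M=\overline A(K)_\m$. By theorem \ref{ihara}, we have $\mathcal H\cdot M\simeq R\otimes_{R^W}M$. By lemma \ref{pairing}, the map $y\otimes f\mapsto\chi(\theta_{-\rho}y)f$ transforms each $T_s$ into $-1$. By the same lemma, its kernel contains no non-zero $R$-submodule.
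\end{proof}

\section{Automorphic congruences}

By proposition \ref{finite}, the space $A(P)_\m\otimes\overline{\mathbb Q}_l$ is a direct sum of spaces $\Pi^{K_N^vP}$. Here $\Pi$ runs, with multiplicities, over the cuspidal representations whose Hecke eigenvalues reduce to $\m$. We say that $\m$ \emph{comes from} these representations.

\subsection{Lowering the level}

\begin{thm}\label{lower}
If $A(I)_\m\neq0$ and $\bar\rho$ is unramified at $v$, then $A(K)_\m\neq0$.
\end{thm}

\begin{proof}
Suppose that $A(K)_\m=0$. By propositions \ref{summand} and \ref{functor}(ii), we have $\FF^j_\m(V\otimes c_K)=0$ for all $j$ and all representations $V$ of $\hG_{ad}$ over $\OO$. The same then holds for all $V$ over $k$, because the Weyl modules lift to $\OO$ and generate the bounded derived category. By theorem \ref{local}(2), the map $\FF^0_\m(\partial)$ is injective.

The morphism $\partial$ is the restriction to $\hg\otimes c_I$ of the morphism $\End U\otimes c_I\to c_I$ given by $\xi\mapsto\tr((r(u)-1)\xi)$. Put $a(g_0)(\xi)=\tr((r(g_0)-1)\xi)$. By proposition \ref{functor}(iv), $\FF_\m^0$ sends this last morphism to the transpose of the reduction of
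$$S_{a,\tau}:H^0_{\End U}(I)_\m\longrightarrow A(I)_\m .$$
So $S_{a,\tau}$ is surjective.

Let $(\beta_{ij})$ be the adjugate of the matrix $(\tr r(g_ig_j))$. For $\xi\in\End U$ we have
$$\delta(g)\,\xi=\sum_{i,j}\beta_{ij}(g)\,\tr(r(g_j)\xi)\,r(g_i).$$
By (\ref{inv}), it follows that $H^0_{\End U}(I)_\m$ is the sum of the images of the operators
$$S_{r(g_i),\gamma}:A(I)_\m\longrightarrow H^0_{\End U}(I)_\m .$$
Now $S_{a,\tau}\circ S_{r(g_i),\gamma}=t(\tau\gamma_i)-t(\gamma_i)$. As $\bar\rho(\tau)=1$, lemma \ref{trace} shows that this operator has its image in $\m A(I)_\m$.

Therefore $A(I)_\m=\m A(I)_\m$, which contradicts Nakayama's lemma.
\end{proof}

\subsection{Raising the level}

\begin{thm}\label{raise}
Suppose that $\m$ comes from a cuspidal representation of level $K^v_NK$ whose Satake parameter at $v$ reduces to $s\in\hT(k)$, and that $\alpha(s)=q$ for some root $\alpha$. Then $\m$ comes from a cuspidal representation $\Pi$ of level $K^v_NI$ with $\Pi_v^K=0$.
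\end{thm}

\begin{proof}
Put $M=\overline A(K)_\m$. The map $g\mapsto g^{-1}$ exchanges $R\cdot1_K$ and $1_K\cdot R$. So the transpose of the degeneracy map for $\m^*$ is
$$D':\overline A(I)_\m\longrightarrow\Hom_{R^W}(R,M),\qquad f\mapsto\bigl(\theta\mapsto\av(\theta f)\bigr).$$
It is surjective by theorem \ref{ihara}. Identify its target with $R\otimes_{R^W}M$ by lemma \ref{pairing}. Formula (\ref{mac}) then says that $D'D$ is the multiplication by $c$.

The module $M$ contains an $R^W$-eigenline $L$ with eigenvalue $s$. The support of $R\otimes_{R^W}L$ is the $W$-orbit of $s$. Since $\alpha(s)=q$, the function $c$ vanishes at some point of this orbit. So $D'D$ is not injective, whereas $D$ is. Thus the surjection $D'$ has a kernel, and
$$\mathrm{rank}\,A(I)_\m>|W|\cdot\mathrm{rank}\,A(K)_\m .$$
An irreducible representation $\Pi_v$ with $\Pi_v^K\neq0$ is a subquotient of an unramified principal series, so it satisfies $\dim\Pi_v^I\leq|W|\dim\Pi_v^K$. Hence one of the representations contributing to $A(I)_\m$ has $\Pi_v^K=0$.
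\end{proof}

\begin{thebibliography}{BHKT}

\bibitem[Al]{Al} J. Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014).

\bibitem[AB]{AB} S. Arkhipov, R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[BR]{BR} R. Bezrukavnikov, S. Riche, \emph{On two modular geometric realizations of an affine Hecke algebra}, preprint (2024).

\bibitem[BHKT]{BHKT} G. B\"ockle, M. Harris, C. Khare, J. Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).

\bibitem[Bo1]{Bo1} P. Boyer, \emph{Local Ihara's lemma and applications}, arXiv (2018).

\bibitem[Bo2]{Bo2} P. Boyer, \emph{Ihara's lemma and level rising in higher dimension}, arXiv:1511.00144; \emph{Ihara's lemma and integral modularity lifting in higher rank}, arXiv:2304.11351.

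\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[DT]{DT} F. Diamond, R. Taylor, \emph{Non-optimal levels of mod $l$ modular representations}, Invent. Math. 115 (1994).

\bibitem[EX]{EX} A. Eteve, C. Xue, \emph{Nearby cycles commute with proper direct image on stacks of shtukas}, preprint (2024).

\bibitem[FR]{FR} J. F{\ae}rgeman, S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv (2022).

\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).

\bibitem[HKP]{HKP} T. Haines, R. Kottwitz, A. Prasad, \emph{Iwahori--Hecke algebras}, J. Ramanujan Math. Soc. 25 (2010).

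\bibitem[Ih]{Ih} Y. Ihara, \emph{On modular curves over finite fields}, in Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press (1975).

\bibitem[Laf]{Laf} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[LZ]{LZ} V. Lafforgue, X. Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv (2018).

\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $z$-adique globale}, arXiv:2602.04978.

\bibitem[MS]{MS} J. Manning, J. Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, Math. Ann. 379 (2021).

\bibitem[OA]{OA} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint (2026).

\bibitem[Ri1]{Ri1} K. Ribet, \emph{Congruence relations between modular forms}, Proc. ICM Warsaw (1983).

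\bibitem[Ri2]{Ri2} K. Ribet, \emph{On modular representations of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ arising from modular forms}, Invent. Math. 100 (1990).

\bibitem[Sa]{Sa} A. Salmon, \emph{Unipotent nearby cycles and the cohomology of shtukas}, Compos. Math. 159 (2023).

\bibitem[St]{St} R. Steinberg, \emph{On a theorem of Pittie}, Topology 14 (1975).

\bibitem[X1]{X1} C. Xue, \emph{Cohomology with integral coefficients of stacks of shtukas}, arXiv:2001.05805.

\bibitem[X2]{X2} C. Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\bibitem[Ya]{Ya} X. Yang, \emph{On Ihara's lemma for definite unitary groups}, arXiv:2504.07504.

\bibitem[Zhu]{Zhu} X. Zhu, \emph{Tame categorical local Langlands correspondence}, arXiv:2504.07482.

\end{thebibliography}

\end{document}
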